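\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\n}{\boldsymbol n}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}

\title{Long-Time Convergence of Volume-Preserving Mean Curvature Flow in Three Dimensions via a Sharp Alexandrov Theorem with Bubbling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that volume-preserving mean curvature flow in $\R^3$ converges to a fixed union of finitely many equal balls, at the rate $\exp(-ct^{1/3})$. The result covers flat flows from every bounded set of finite perimeter, global smooth embedded flows, and a class of structure-preserving time discretizations. The area need not be small, and the limiting balls may touch. The main tool is a quantitative Alexandrov theorem that remains sharp in the presence of bubbling. If the mean curvature of a boundary is within $\varepsilon$ of a constant in $L^2$, then the enclosed set is within $O(\varepsilon)$ in volume, and within $O(\varepsilon|\log\varepsilon|)$ in distance, of a union of disjoint equal balls, and the areas differ by $O(\varepsilon^2|\log\varepsilon|^2)$. The first two bounds are optimal, and the third is optimal up to one logarithmic factor. The proof treats the necks between touching balls as point forces and needs no information on their number, shape, or topology.
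\end{abstract}

\section{Introduction}

Volume-preserving mean curvature flow (VP-MCF) is a basic model for an interface that lowers its area while enclosing a fixed volume. It describes attachment-limited coarsening and arises as a singular limit in phase separation \cite{MSS,RS}. Let $\Gamma(t)=\partial\Omega(t)\subset\R^3$ be a closed surface with mean curvature $\HH$, outward normal velocity $V$, and area $P(\Omega(t))$. The flow is
\begin{equation}\label{eq:flow}
V=\overline\HH-\HH,
\end{equation}
where $\overline\HH$ is the average of $\HH$ over $\Gamma(t)$. Its smooth solutions satisfy
\begin{equation}\label{eq:structure}
\frac{\mathrm d}{\mathrm dt}|\Omega(t)|=0,
\qquad
\frac{\mathrm d}{\mathrm dt}P(\Omega(t))=-\|\HH-\overline\HH\|_{L^2(\Gamma(t))}^2 .
\end{equation}

Much numerical work on \eqref{eq:flow}, and on surface diffusion, aims to retain these two properties. The parametric methods of Barrett, Garcke, and N\"urnberg dissipate area \cite{BGN}, and Bao and Zhao \cite{BZ} added exact volume conservation. Higher-order methods with one or both properties appear in \cite{DY,MR,ZAF}. Bao, Li, and Wang \cite{BLW} obtained both properties at arbitrary order for both flows. For mean curvature flow, the error analysis of the underlying method on bounded time intervals has also advanced recently \cite{Li1,Li2,Rao}.

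One reason to build \eqref{eq:structure} into a scheme is the expectation that these properties drive the surface to an equilibrium. In three dimensions, this is known only in special cases, even for the flow itself. Huisken \cite{Hu} proved convergence for convex surfaces, and Escher and Simonett \cite{ES} for surfaces near a sphere. General surfaces can become singular, and Mugnai, Seis, and Spadaro \cite{MSS} constructed global weak solutions, called flat flows, as limits of a variational time discretization. For a fixed time step, convergence to balls is proved in \cite{MPS}. In the plane, every flat flow converges exponentially to a union of equal discs \cite{JMPS}. In $\R^3$, Julin and Niinikoski \cite{JN} showed that a flat flow approaches a union of equal balls whose centers may depend on time. Julin, Morini, Oronzio, and Spadaro \cite{JMOS} proved exponential convergence when these balls stay a fixed distance apart, for instance when the area is too small to allow two of them. To our knowledge, convergence without such a condition has remained open.

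The obstacle is bubbling. A connected surface of almost constant mean curvature can be close to several tangent spheres joined by small necks \cite{CM,DMMN}. To obtain convergence from \eqref{eq:structure} by the argument of {\L}ojasiewicz and Simon \cite{Si83}, one must bound the excess area by a power greater than one of $\varepsilon=\|\HH-\overline\HH\|_{L^2}$. The bound $C\varepsilon^2$ holds in the plane \cite{JMPS} and near a single sphere \cite{JMOS}. The quantitative Alexandrov theorems that allow tangent spheres \cite{CM,JN,Po} do not reach such a power.

In this paper, we determine the optimal distance estimates in the presence of bubbling. Under a perimeter bound, Theorem~\ref{thm:alexandrov} gives a union $F$ of disjoint equal balls with $|F|=|\Omega|$ such that
\[
|\Omega\triangle F|\le C\varepsilon,\qquad
\sup_{\Omega\triangle F}\dist(\cdot,\partial F)\le C\varepsilon|\log\varepsilon|,\qquad
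|P(\Omega)-P(F)|\le C\varepsilon^2|\log\varepsilon|^2 .
\]
The first two bounds cannot be improved. In the third, at least one logarithm is necessary, so the quadratic inequality of \cite{JMOS,JMPS} fails for tangent spheres. We deduce in Theorem~\ref{thm:convergence} that every flat flow in $\R^3$ converges to a fixed union of balls. The same theorem applies to global smooth embedded flows and to time discretizations that satisfy a discrete form of \eqref{eq:structure}.

The proof does not resolve the necks. We measure the height of $\Gamma$ above the nearest sphere and show that the excess area is quadratic in the maximal height. To first order, the height solves the Jacobi equation on each sphere, with unknown forces at the contact points. Embeddedness makes these forces attractive, and Minkowski's identity bounds their sum by $C\varepsilon$, so each force is $O(\varepsilon)$. Comparison with a Delaunay surface then bounds the maximal height.

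Several ingredients have earlier sources. We start from the closeness theorem of \cite{JN}. Our count of sheets follows the Lipschitz approximation arguments of Allard and Brakke \cite{Al,Br}. The one-sided estimates use the normal map of Montiel and Ros \cite{MoRo} and the Alexandrov--Bakelman--Pucci method, which Sch\"atzle \cite{Sch} applied to height functions of varifolds. Balancing of neck forces is familiar from constant mean curvature surfaces \cite{Ka}. {\L}ojasiewicz inequalities near bubble trees were obtained for other functionals in \cite{MRS}. The passage from the static inequality to the flow follows \cite{JMPS,Si83}.

Section~\ref{sec:geometry} sets up the geometry near a union of balls. Section~\ref{sec:quadratic} proves the quadratic estimates, and Section~\ref{sec:alexandrov} proves the Alexandrov theorem. The flows are treated in Section~\ref{sec:flows}. Section~\ref{sec:examples} examines optimality, and Section~\ref{sec:conclusions} lists what remains open.

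\section{Geometry near a union of balls}\label{sec:geometry}

This section collects the compactness tools and chooses the centers of the balls.

\subsection{Geometric setting}

Throughout, $\Omega\subset\R^3$ is a bounded open set with $C^2$ boundary $\Gamma$, outward unit normal $\n$, and area measure $\mu$. The mean curvature $\HH$ is the sum of the principal curvatures, so that $\HH=2$ on the boundary of the unit ball $B$. On $\Gamma$, the symbols $\nabla$ and $\Delta_\Gamma$ denote the surface gradient and the Laplace--Beltrami operator. We use the following result.

\begin{theorem}[Julin and Niinikoski \cite{JN}]\label{thm:JN}
For each $\Lambda>0$ there are $\varepsilon_*,C,\alpha>0$ with the following property. Suppose that $P(\Omega)\le\Lambda$, $|\Omega|\ge1/\Lambda$, and $\varepsilon:=\|\HH-\lambda\|_{L^2(\Gamma)}\le\varepsilon_*$ for some $\lambda\in\R$. Then $1/C\le\lambda\le C$, and there is a finite union $F$ of disjoint open balls of radius $2/\lambda$ such that
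\[
\sup_{\Omega\triangle F}\dist(\cdot,\partial F)+|P(\Omega)-P(F)|\le C\varepsilon^\alpha .
\]
\end{theorem}

We also use Simon's monotonicity inequality \cite{Si93}, \cite[Appendix~A]{KS}: for every $\beta>0$,
\begin{equation}\label{eq:mono}
\frac{\mu(B_s(x))}{s^2}\le(1+\beta)\frac{\mu(B_\rho(x))}{\rho^2}+C_\beta\int_{B_\rho(x)}\HH^2\dd\mu,
\qquad 0<s<\rho .
\end{equation}
For $x\in\Gamma$, the left-hand side tends to $\pi$ as $s\to0$.

\subsection{Counting sheets}

Let $Q\in\{1,2\}$. Consider surfaces $\Gamma_k$ through the origin such that
\begin{equation}\label{eq:blowup}
\int_{B_s}\HH^2\dd\mu_k\to0,\qquad \limsup_{k\to\infty}\mu_k(B_s)\le(Q+\tfrac14)\pi s^2\qquad\text{for all }s>0 .
\end{equation}
By Allard's compactness theorem \cite{Al}, a subsequence converges to a stationary integral varifold. The lower density bound in \eqref{eq:mono} shows that the supports converge locally in Hausdorff distance.

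\begin{lemma}[Flat limits]\label{lem:flat}
Let $e$ be a unit vector. Suppose that $\int_{B_s}|\n\times e|^2\dd\mu_k\to0$ for all $s$, or that the limit lies in a slab $\{|x\cdot e|\le L\}$. Then the limit is a sum of at most $Q$ planes orthogonal to $e$, counted with multiplicity.
\end{lemma}

\begin{proof}
In the second case, testing the limit with $\zeta^2(x\cdot e)e$ gives $\int\zeta^2|\n\times e|^2\le4L^2\int|D\zeta|^2$. The right-hand side tends to zero for logarithmic cutoffs $\zeta$, because the area grows quadratically. In both cases, therefore, almost all tangent planes of the limit are orthogonal to $e$. Testing with fields orthogonal to $e$ shows that its weight measure is invariant under translations orthogonal to $e$. Integrality and the area bound finish the proof.
\end{proof}

\begin{lemma}[Number of sheets]\label{lem:sheets}
There is $\eta\in(0,1)$ with the following property. Let $Q\in\{1,2\}$, $R>0$, and $|e|=1$. Call $x\in\Gamma$ \emph{$(Q,R)$-controlled} if
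\[
\mu(B_R(x))\le(Q+\tfrac14)\pi R^2,\qquad \int_{B_R(x)}\HH^2\dd\mu\le\eta .
\]

(a) There are no $Q+1$ distinct controlled points such that each point satisfies $\int_{B_\rho(x)}|\n\times e|^2\dd\mu\le\eta\rho^2$ for all $\rho\le R$, and each pair satisfies $|x-x'|\le\eta R$ and $|(x-x')\times e|\le\eta|x-x'|$.

(b) Suppose that $x$ is controlled, $\rho\le\eta R$, and $\int_{B_{\rho/\eta}(x)}|\n\times e|^2\dd\mu\le\eta\rho^2$. Then the disc with center $x$, radius $2\rho$, and normal $e$ lies within $\rho/2$ of $\Gamma$.
\end{lemma}

\begin{proof}
Suppose that (a) or (b) fails along a sequence with $\eta\to0$, and rotate so that $e$ is fixed. By \eqref{eq:mono}, the dilations about a controlled point at any scale $\rho\le\eta R$ satisfy \eqref{eq:blowup}. In (b), Lemma~\ref{lem:flat} shows that the limit at scale $\rho$ contains the plane $e^\perp$. Hausdorff convergence then gives a contradiction.

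In (a), let $x,x'$ be a closest pair and let $\rho=|x-x'|$. The limit about $x$ at scale $\rho$ contains two distinct planes, which settles $Q=1$. For $Q=2$, it gives $\mu(B_{L\rho}(x))\ge1.9\pi L^2\rho^2$ for a fixed large $L$. Let $\rho'$ be the diameter of the three points, and take the limit about $x$ at scale $\rho'$. If $\rho/\rho'$ stays away from zero, this limit contains three distinct planes. If $\rho/\rho'\to0$, its density at the origin is at least $1.9$ by \eqref{eq:mono}. The plane through the origin then has multiplicity at least two, and the third point gives another plane. Both cases contradict Lemma~\ref{lem:flat}.
\end{proof}

\subsection{Admissible centers}\label{sec:centers}

Until the proof of Theorem~\ref{thm:alexandrov}, we consider a sequence of sets with perimeters bounded above, volumes bounded below, and
\[
\HH=2+f,\qquad 0<\varepsilon:=\|f\|_{L^2(\Gamma)}\to0 .
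\]
We omit the index and pass to subsequences freely. All statements concern large indices, and the constants $C,c>0$ do not depend on the index.

\begin{definition}[Admissible centers]
Points $x_1,\dots,x_N$ are \emph{$h$-admissible} if
\begin{equation}\label{eq:admissible}
|x_i-x_j|\ge2-h\quad(i\ne j),\qquad \bigcup_jB_{1-h}(x_j)\subset\Omega\subset\bigcup_jB_{1+h}(x_j).
\end{equation}
\end{definition}

By Theorem~\ref{thm:JN}, there is a fixed $N$ such that $P(\Omega)\to4\pi N$ and
\[
h_*:=\inf\{h\ge\varepsilon:\text{there are $h$-admissible points }x_1,\dots,x_N\}\to0 .
\]
Let $V_j$ be the closed Voronoi cell of $x_j$. We call $W_{ij}=V_i\cap V_j$ a \emph{wall} and set $c_{ij}=(x_i+x_j)/2$. For $h$-admissible points with $h$ small, no point of $\overline\Omega$ lies in three cells. Pythagoras' theorem gives
\begin{equation}\label{eq:walls}
\overline\Omega\cap W_{ij}\subset B_{2\sqrt h}(c_{ij}).
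\end{equation}

\begin{lemma}[Centering]\label{lem:center}
There are $h$-admissible points, with $h=C_1h_*$ for a constant $C_1\ge1$, such that all walls are transversal to $\Gamma$ and $\bigl|\int_{\Omega\cap V_j}(x-x_j)\dd x\bigr|\le Ch^2$.
\end{lemma}

\begin{proof}
Start from $2h_*$-admissible points and replace each by the barycenter of $\Omega\cap V_j$. This set lies between concentric balls of radii $1\pm2h_*$. Hence the points move by $O(h_*)$ and remain $O(h_*)$-admissible. By \eqref{eq:walls}, the old and new sets $\Omega\cap V_j$ differ only in regions of thickness $O(h_*)$ and diameter $O(\sqrt{h_*})$. The new barycenters are therefore within $O(h_*^2)$ of the new points. A further displacement of size at most $h_*^2$ gives transversality, by Sard's theorem.
\end{proof}

We fix these points and this $h$. We may assume that each $|x_i-x_j|$ converges in $[2,\infty]$, and we call $(i,j)$ a \emph{contact pair} if the limit is $2$. Only the walls of contact pairs can meet $\overline\Omega$. For each $j$, the \emph{contact directions} $y_{ij}=(x_i-x_j)/|x_i-x_j|$ converge, along a subsequence, to distinct points of $\Sp$.

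Since $P(\Omega)\to4\pi N$, lower semicontinuity shows that $\mu$, translated by any one of the centers, converges weakly to the area measure of the limiting spheres. A small ball meets at most two of these spheres, and $\int_{B_\rho(x)}\HH^2\dd\mu\le8\mu(B_\rho(x))+2\varepsilon^2$. We can therefore fix a small $r_0$, and then $r_1\ll r_0^2$, with the following properties:
\begin{itemize}
\item every point of $\Gamma$ is $(2,r_0)$-controlled;
\item every point of $\Gamma$ at distance at least $r_0/2$ from the midpoints of all contact pairs is $(1,r_1)$-controlled.
\end{itemize}
We take $r_0$ as small as needed in terms of $\eta$ and the limiting configuration. By \eqref{eq:mono}, $\mu(B_\rho(x))\le C\rho^2$ for $x\in\Gamma$, with an absolute constant when $\rho\le r_0$. Using \eqref{eq:mono} with arbitrarily small outer radii, we also see that dilations about points of $\Gamma$, at scales tending to zero, satisfy \eqref{eq:blowup} with $Q=2$.

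\section{Quadratic estimates}\label{sec:quadratic}

We now show that the tilt, the excess number of sheets, and the excess area are all $O(h^2)$.

\subsection{The height function}

On $\Gamma_j=\Gamma\cap V_j$, set
\[
w=\tfrac12\bigl(|x-x_j|^2-1\bigr),\qquad p=(x-x_j)\cdot\n .
\]
The function $w$ is Lipschitz on $\Gamma$, and $|w|\le2h$. On each $\Gamma_j$,
\begin{equation}\label{eq:w}
|\nabla w|=|\n\times(x-x_j)|,\qquad p^2+|\nabla w|^2=1+2w,\qquad \Delta_\Gamma w=2(1-p)-fp .
\end{equation}
In particular,
\begin{equation}\label{eq:p}
|p|\le1+w,\qquad |p|=1+w+O(w^2+|\nabla w|^2).
\end{equation}

\begin{lemma}[Tilt estimate]\label{lem:tilt}
We have
\[
\bigl|P(\Omega)-3|\Omega|\bigr|\le C\varepsilon,\qquad \int_\Gamma|1-p|\dd\mu\le Ch,\qquad \int_\Gamma|\nabla w|^2\dd\mu\le Ch^2 .
\]
\end{lemma}

\begin{proof}
On each component of $\Gamma$, apply Minkowski's identity $2\int\mathrm d\mu=\int\HH\,(x-x_0)\cdot\n\dd\mu$ with $x_0$ on that component. The components have bounded diameter by \eqref{eq:admissible}, so summation gives the first estimate.

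The divergence theorem on the sets $\Omega\cap V_j$ and \eqref{eq:walls} give $\int_\Gamma p\dd\mu=3|\Omega|+O(h)$. Since $\varepsilon\le h$, we obtain $\int_\Gamma(1-p)\dd\mu=O(h)$. The second estimate follows because $1-p\ge-2h$.

For Lipschitz $\zeta$, integration by parts on each $\Gamma_j$ gives
\[
\int_\Gamma\nabla w\cdot\nabla\zeta\dd\mu=\int\zeta\dd\nu-\int_\Gamma\zeta\bigl(2(1-p)-fp\bigr)\dd\mu .
\]
Here $\nu$ is carried by the curves $\Gamma\cap W_{ij}$. Its density is the scalar product of $x_i-x_j$ with the outer conormal of $\Gamma_j$, so $\nu\ge0$. Taking $\zeta=1$ gives $\nu(\Gamma)\le Ch$. Taking $\zeta=w$ then gives the third estimate.
\end{proof}

\subsection{The crossing number}

Let $\pi_j(x)=(x-x_j)/|x-x_j|$, and let $m_j(y)$ be the number of points of $\Gamma_j$ with $\pi_j(x)=y$. The area formula reads
\begin{equation}\label{eq:area}
\int_{\Gamma_j}\zeta\,\frac{|p|}{|x-x_j|^3}\dd\mu=\int_{\Sp}\ \sum_{x\in\Gamma_j\cap\pi_j^{-1}(y)}\zeta(x)\dd y .
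\end{equation}
For fixed $j$, we attach a path and a number $Q$ to each direction $y$. If $y$ makes an angle less than $r_0$ with a contact direction $y_{ij}$, the path follows the ray from $x_j$ to $W_{ij}$ and then goes straight to $x_i$. In this case we set $Q=2$. Otherwise, the path is the part of the ray in $V_j$, and $Q=1$.

Let $m(y)$ be the number of points of $\Gamma$ on the path. For almost every $y$, it equals $m_j(y)$ if $Q=1$, and $m_j(y)+m_i(y^*)$ if $Q=2$, where $y^*$ is the mirror image of $y$. The path starts in $\Omega$, and it ends in $\Omega$ exactly when $Q=2$. Thus $m-Q$ is even for almost every $y$.

\begin{lemma}[Crossing number]\label{lem:cross}
For every $j$, we have $\int_{\Sp}|m-Q|\dd y\le Ch^2$.
\end{lemma}

\begin{proof}
Call a ball $B_\rho(x)$ with $x\in\Gamma$ and $\rho\le r_0$ \emph{bad} if $\int_{B_\rho(x)}|\nabla w|^2\dd\mu>r_0^2\rho^2$. Let $\mathcal B$ be the union of the bad balls. By Vitali's covering lemma and Lemma~\ref{lem:tilt}, $\mathcal B$ is covered by balls centered on $\Gamma$ whose squared radii sum to at most $Ch^2$. Hence $\mu(\mathcal B)\le Ch^2$, and the directions whose paths meet $\mathcal B$ have measure at most $Ch^2$. By \eqref{eq:area}, the number of crossings in $\mathcal B$ has integral at most $Ch^2$. It remains to prove two claims.

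\emph{A path has at most $Q$ crossings outside $\mathcal B$.} Set $(e,R)=(y,r_1)$ if $Q=1$, and $(e,R)=(y_{ij},r_0)$ if $Q=2$. Every crossing $x$ is $(Q,R)$-controlled. On $B_R(x)$, the direction from the nearest center is within $Cr_0$ of $\pm e$. If $\rho\le R$ and $B_\rho(x)$ is not bad, then \eqref{eq:w} gives
\begin{equation}\label{eq:good}
\int_{B_\rho(x)}|\n\times e|^2\dd\mu\le Cr_0^2\rho^2,
\end{equation}
with an absolute constant. Two crossings are at distance at most $2h$ if $Q=1$, and at most $2r_0^2$ if $Q=2$. The chord between them makes an angle at most $r_0$ with $\pm e$. Lemma~\ref{lem:sheets}(a) proves the claim.

\emph{If $m<Q$, the path meets $\mathcal B$.} By parity, $Q=2$ and $m=0$, so the path lies in $\Omega$. Let $x\in\Gamma$ be a point closest to the path, at distance $\rho$. By \eqref{eq:walls}, $\rho\le C\sqrt h$. Then \eqref{eq:admissible} gives $|x-c_{ij}|\le C\sqrt h$. If $B_{\rho/\eta}(x)$ were not bad, it would satisfy \eqref{eq:good}. By Lemma~\ref{lem:sheets}(b), the disc with center $x$, radius $2\rho$, and normal $e$ would lie within $\rho/2$ of $\Gamma$. The path meets this disc, which contradicts the definition of $\rho$. Thus $B_{\rho/\eta}(x)$ is bad, and it meets the path.
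\end{proof}

Call a direction \emph{free} if its ray from $x_j$ does not meet $\overline\Omega\cap\partial V_j$. By \eqref{eq:walls}, every direction at angle at least $\ell:=4\sqrt h$ from the contact directions is free. For almost every free $y$, the number $m_j(y)$ is odd, and so is $m_i(y^*)$ when $Q=2$. Moreover, exactly $(m_j(y)-1)/2$ points of $\Gamma_j$ on the ray have $p<0$. Lemma~\ref{lem:cross} and \eqref{eq:area} therefore give
\begin{equation}\label{eq:free}
\int_{\{y\text{ free}\}}(m_j-1)\dd y+\int_{\{x\in\Gamma_j:\,\pi_j(x)\text{ free}\}}(|p|-p)\dd\mu\le Ch^2 .
\end{equation}

\subsection{Radial profiles and the excess area}

We describe $\Omega\cap V_j$ by the function
\[
u_j(y)=\int_0^\infty\mathbf 1_{\Omega\cap V_j}(x_j+ty)\,t^2\dd t-\frac13,\qquad y\in\Sp .
\]
Its definition gives $\sum_j\int_{\Sp}u_j\dd y=|\Omega|-4\pi N/3$.

\begin{lemma}[Radial profiles]\label{lem:profile}
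For bounded measurable $\psi$ on $\Sp$,
\begin{gather}
\Bigl|\int_{\Sp}u_j\psi\dd y-\int_{\Gamma_j}w\,(\psi\circ\pi_j)\dd\mu\Bigr|\le Ch^2\|\psi\|_\infty,\label{eq:uw}\\
|Du_j|(\Sp)\le Ch,\qquad \Bigl|\int_{\Sp}u_j\,y\dd y\Bigr|\le Ch^2,\label{eq:bv}\\
\int_{\Gamma_j}|w|\dd\mu\le C\|u_j\|_{L^1}+Ch^2 ,\label{eq:wL1}
\end{gather}
where $|Du_j|$ is the total variation measure.
\end{lemma}

\begin{proof}
On almost every ray, $u_j$ is the sum of $\pm(t^3-1)/3$ over the radii $t$ at which the ray leaves or enters $\Omega\cap V_j$. Points on walls contribute $O(h)$ on a set of directions of measure $O(h)$. By \eqref{eq:area}, the other points contribute $\int_{\Gamma_j}(\psi\circ\pi_j)\,p\,(w+O(w^2))\dd\mu$ to $\int u_j\psi$. Lemma~\ref{lem:tilt} gives \eqref{eq:uw}.

Let $X$ be a smooth tangent field on $\Sp$ with $|X|\le1$. The field $|x-x_j|\,X\circ\pi_j$ has divergence $(\operatorname{div}_{\Sp}X)\circ\pi_j$. The divergence theorem on $\Omega\cap V_j$ gives
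\[
\int_{\Sp}u_j\operatorname{div}_{\Sp}X\dd y\le\int_{\Gamma_j}|\nabla w|\dd\mu+Ch\le Ch .
\]
Also, $\int u_jy\dd y=\int_{\Omega\cap V_j}(x-x_j)\dd x+O(h^2)$. Lemma~\ref{lem:center} completes the proof of \eqref{eq:bv}.

For \eqref{eq:wL1}, use $1\le C(|p|+|\nabla w|^2)$ and apply \eqref{eq:area} with $\zeta=|w|$. On free rays with one crossing, $|w|\le2|u_j|$. The other free rays contribute $O(h^3)$, by \eqref{eq:free}. The remaining part of $\Gamma_j$ lies in boundedly many balls of radius $C\sqrt h$, so it contributes $O(h^2)$.
\end{proof}

\begin{proposition}[Excess area and volume]\label{prop:quant}
We have
\[
\Bigl|P(\Omega)-2|\Omega|-\frac{4\pi N}3\Bigr|\le Ch^2,\qquad
\Bigl||\Omega|-\frac{4\pi N}3\Bigr|\le C(\varepsilon+h^2).
\]
\end{proposition}

\begin{proof}
The reflection $y\mapsto y^*$ preserves measure, so Lemma~\ref{lem:cross} gives $\sum_j\int m_j\dd y=4\pi N+O(h^2)$. By \eqref{eq:area}, \eqref{eq:p}, and Lemma~\ref{lem:tilt},
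\[
\sum_j\int_{\Sp}m_j\dd y=\int_\Gamma|p|(1+2w)^{-3/2}\dd\mu=P(\Omega)-2\int_\Gamma w\dd\mu+O(h^2).
\]
Taking $\psi=1$ in \eqref{eq:uw} gives $\int_\Gamma w\dd\mu=|\Omega|-4\pi N/3+O(h^2)$. This proves the first estimate. The second follows from $P(\Omega)=3|\Omega|+O(\varepsilon)$.
\end{proof}

\section{A sharp Alexandrov theorem with bubbling}\label{sec:alexandrov}

We first bound the profiles in $L^1$, and then bound $h$. In this section, $\Delta$ is the Laplacian on $\Sp$.

\subsection{The Jacobi equation with point forces}

\begin{lemma}[Linearized equation]\label{lem:linear}
There are numbers $q_{ij}$, indexed by the ordered contact pairs, such that for every $j$ and every $\psi\in C^2(\Sp)$,
\begin{equation}\label{eq:linear}
\Bigl|\int_{\Sp}u_j(\Delta+2)\psi\dd y+\sum_iq_{ij}\psi(y_{ij})\Bigr|\le C\varepsilon\|\psi\|_\infty+Ch^{3/2}\|\psi\|_{C^2}.
\end{equation}
\end{lemma}

\begin{proof}
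Let $\zeta_i$ be a cutoff that equals one on the cap of radius $\ell$ about $y_{ij}$ and vanishes outside the cap of radius $2\ell$. We choose it with first and second derivatives of orders $h^{-1/2}$ and $h^{-1}$. The part of $\Gamma_j$ over these caps has area $O(h)$. Set $\theta=(1-\sum_i\zeta_i)\psi$ and $\Theta=\theta\circ\pi_j$.

The function $\Theta$ vanishes near the boundary of $\Gamma_j$ and is supported over free directions. Green's identity, \eqref{eq:w}, \eqref{eq:p}, and \eqref{eq:free} give
\[
\int_{\Gamma_j}w\,\Delta_\Gamma\Theta\dd\mu=\int_{\Gamma_j}\Theta\bigl(2(1-p)-fp\bigr)\dd\mu=-2\int_{\Gamma_j}w\,\Theta\dd\mu+O(\varepsilon+h^2)\|\psi\|_\infty .
\]
We have $\Delta_\Gamma\Theta=\Delta_{\R^3}\Theta-D^2\Theta(\n,\n)-\HH\,D\Theta\cdot\n$. Since $\Theta$ is constant on rays, this yields
\[
|\Delta_\Gamma\Theta-(\Delta\theta)\circ\pi_j|\le C|\nabla^2\theta|\bigl(|w|+|\nabla w|^2\bigr)+C|\nabla\theta|(1+|f|)|\nabla w|,
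\]
where the derivatives of $\theta$ are taken on $\Sp$ and evaluated at $\pi_j(x)$. Multiply by $|w|\le2h$, integrate, and use Lemma~\ref{lem:tilt}. Over the caps, the result is at most
\[
Ch\bigl(h^{-1}h^2+h^{-1/2}(\sqrt h+\varepsilon)h\bigr)\|\psi\|_{C^2}\le Ch^2\|\psi\|_{C^2}.
\]
The same final bound holds outside the caps. Hence
\[
\Bigl|\int_{\Gamma_j}w\,\bigl((\Delta+2)\theta\bigr)\circ\pi_j\dd\mu\Bigr|\le C\varepsilon\|\psi\|_\infty+Ch^2\|\psi\|_{C^2}.
\]
On the $i$th cap, $(\Delta+2)(\zeta_i\psi)=\psi(y_{ij})\Delta\zeta_i+O(h^{-1/2})\|\psi\|_{C^2}$, and the integral of $|w|$ over this cap is $O(h^2)$. Set $q_{ij}=-\int_{\Gamma_j}w\,(\Delta\zeta_i)\circ\pi_j\dd\mu$. Adding the contributions of the caps and applying \eqref{eq:uw} to $(\Delta+2)\psi$ proves \eqref{eq:linear}.
\end{proof}

\subsection{The sign of the forces}

Let $d=\max_j(1-\dist(x_j,\Gamma))_+$ be the depth to which $\Gamma$ enters the unit balls. Then $B_{1-d}(x_j)\subset\Omega$ for all $j$.

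\begin{lemma}[Inner balls]\label{lem:inner}
We have
\[
d\le C\Bigl(\sum_j\|u_j\|_{L^1}+\varepsilon+h^2\Bigr),\qquad
|x_i-x_j|\ge2-2d-Ch^2,\qquad u_j\ge-d-Ch^2 .
\]
\end{lemma}

\begin{proof}
For the first estimate, assume $d>0$ and choose $j$ with $\dist(x_j,\Gamma)=1-d$. Each $z\in B_{d/8}(x_j)$ can be written as $z=x-t\n(x)$, where $x\in\Gamma$ is a nearest point and $|t-(1-d)|\le d/8$. Let $\mathcal C$ be the set of these nearest points. If $\kappa_1,\kappa_2$ are the principal curvatures at $x$, then $1-t\kappa_1\ge0$ and $1-t\kappa_2\ge0$. The Jacobian of $(x,t)\mapsto x-t\n(x)$ therefore satisfies
\[
(1-t\kappa_1)(1-t\kappa_2)\le(1-t\HH/2)^2\le C(d^2+f^2).
\]
The area formula gives $d^3\le Cd\,(d^2\mu(\mathcal C)+\varepsilon^2)$. Thus either $d\le C\varepsilon$ or $\mu(\mathcal C)\ge c$. On $\mathcal C$ we have $|x-x_j|\le1-3d/4$, and hence $w\le-d/2$. The first estimate follows from \eqref{eq:wL1}.

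Suppose next that $\rho^2:=(1-d)^2-|x_i-x_j|^2/4>0$. The paths through $W_{ij}\cap B_\rho(c_{ij})$ lie in the two inner balls, so they have $m=0$. Their directions have measure at least $c\rho^2$, and Lemma~\ref{lem:cross} gives $\rho^2\le Ch^2$. This proves the second estimate. It follows that $\Omega\cap V_j$ contains the ball of radius $1-d-Ch^2$ about $x_j$, which gives the third.
\end{proof}

\begin{proposition}[Linear bound]\label{prop:L1}
We have $\sum_j\|u_j\|_{L^1}+d\le C(\varepsilon+h^{5/4})$.
\end{proposition}

\begin{proof}
Set $q=\sum_{i,j}|q_{ij}|$. Let $|\varphi|\le1$, and let $\varphi_s$ be its convolution with a smooth rotationally symmetric probability kernel of width $s=h^{1/4}$. The total variation bound in \eqref{eq:bv} gives $|\int u_j(\varphi-\varphi_s)\dd y|\le Csh$. The kernel of $\Delta+2$ consists of the linear functions. By elliptic estimates, we can write
\[
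\varphi_s=(\Delta+2)\psi+a\cdot y,\qquad |a|+\|\psi\|_\infty\le C,\qquad \|\psi\|_{C^2}\le C/s .
\]
Using \eqref{eq:bv} and \eqref{eq:linear}, and taking the supremum over $\varphi$, we bound $\|u_j\|_{L^1}$. Together with Lemma~\ref{lem:inner}, this gives
\begin{equation}\label{eq:L1q}
\sum_j\|u_j\|_{L^1}+d\le C(q+\varepsilon+h^{5/4}).
\end{equation}
Taking $\psi=1$ in \eqref{eq:linear}, summing over $j$, and using Proposition~\ref{prop:quant}, we also obtain
\begin{equation}\label{eq:virial}
\Bigl|\sum_{i,j}q_{ij}\Bigr|\le C(\varepsilon+h^{3/2}).
\end{equation}

Suppose that $q/(\varepsilon+h^{5/4})\to\infty$ along a subsequence. By \eqref{eq:L1q}, we may assume that $u_j/q$ converges weakly to a measure $\hat u_j$, that $q_{ij}/q\to\hat q_{ij}$, and that $y_{ij}\to\hat y_{ij}$. Then \eqref{eq:linear} and \eqref{eq:virial} give
\[
(\Delta+2)\hat u_j=-\sum_i\hat q_{ij}\delta_{\hat y_{ij}},\qquad \sum_{i,j}|\hat q_{ij}|=1,\qquad \sum_{i,j}\hat q_{ij}=0 .
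\]
Near $\hat y_{ij}$, the distribution $\hat u_j$ is the sum of $-\frac{\hat q_{ij}}{2\pi}\log|y-\hat y_{ij}|$ and a bounded function. Lemma~\ref{lem:inner} and \eqref{eq:L1q} show that $\hat u_j$ is bounded below. Hence all $\hat q_{ij}$ are nonnegative, which is a contradiction. Thus $q\le C(\varepsilon+h^{5/4})$, and \eqref{eq:L1q} finishes the proof.
\end{proof}

\subsection{The logarithmic height bound}

The next lemma shows that an outward bump of height and width $h$ raises the profile by about $h/\log(1/h)$ on a region of fixed size.

\begin{lemma}[Delaunay barrier]\label{lem:barrier}
Fix $b\in(0,1)$. Suppose that, for some $j$ and some $e\in\Sp$, the set $\Omega$ contains the cone
\begin{equation}\label{eq:cone}
\{x_j+ty:\ y\in\Sp,\ |y-e|\le h,\ 0\le t\le1+bh\}.
\end{equation}
Then $h\le C(\varepsilon+h^{5/4})\log(1/h)$, where $C$ may depend on $b$.
\end{lemma}

\begin{proof}
Choose coordinates $(\xi,z)\in\R^2\times\R$ in which $x_j=(0,1)$ and $e=(0,-1)$. Write $r=|\xi|$ and $S(r)=1-\sqrt{1-r^2}$, and let $r_2$ be a small absolute constant. For $r\le r_2$, set
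\[
U(\xi)=\sup\{z\in[-1,\tfrac12]:(\xi,z)\notin\Omega\},
\]
with the value $-1$ if this set is empty. The function $U$ is upper semicontinuous. The inner ball gives $U\le S+2d$, and the cone gives $U\le-bh/2$ for $r\le h/2$.

\emph{The barrier.} Let $\kappa=bh/(4\log(1/h))$. On the annulus $A=\{h/2\le r\le r_2\}$, define a radial function $g$ by
\[
\frac{g'}{\sqrt{1+(g')^2}}=r+\frac\kappa r,\qquad g(r_2)=S(r_2)+2d .
\]
Its graph has mean curvature $2$. Since $\kappa/h\to0$, we have
\[
|g'|\le1,\qquad \frac\kappa r\le g'-S'\le\frac{2\kappa}r,\qquad \int_A|D^2g|^2\dd\xi\le C\Bigl(r_2^2+\frac{\kappa^2}{h^2}\Bigr).
\]
In particular, $g\ge S+2d-bh/2$. Hence $U\le g$ on $\partial A$, and $M:=\max_A(U-g)\le bh/2$.

\emph{The comparison.} Suppose that $M>0$, and set $\sigma_0=M/(4r_2)$. For each $\sigma\in\R^2$ with $|\sigma|\le\sigma_0$, the function $U-g-\sigma\cdot\xi$ attains its maximum at an interior point $\xi$ of $A$. The point $(\xi,U(\xi))$ belongs to $\Gamma$. Near it, $\Gamma$ is the graph of a $C^2$ function $v$, and $\Omega$ lies above this graph. At $\xi$ we have $Dv=Dg+\sigma$ and $D^2v\le D^2g$.

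Write the mean curvature of a graph as $\mathsf a(Dv):D^2v$, where $\mathsf a$ is smooth and uniformly elliptic for bounded slopes. At the contact point, $\mathsf a(Dv):D^2(g-v)\le|f|+C\sigma_0|D^2g|$. Therefore
\[
0\le\det D^2(g-v)\le C\bigl(f^2+\sigma_0^2|D^2g|^2\bigr).
\]
The map $Dv-Dg$ sends the contact points onto the disc of radius $\sigma_0$, and there is at most one contact point over each $\xi$. The area formula gives
\[
\pi\sigma_0^2\le C\varepsilon^2+C\sigma_0^2\bigl(r_2^2+\kappa^2/h^2\bigr),
\]
with an absolute constant. For $r_2$ small, the last term is absorbed. Thus $M\le C\varepsilon$ in all cases.

\emph{The profile.} For $r_2/4\le r\le r_2/2$, we now have $U\le S-\kappa'$, where $\kappa'=\kappa\log2-2d-C\varepsilon$. If $\kappa'>0$, then $\Omega$ contains the segments of length $1+\kappa'/2$ from $x_j$ in a set of directions of measure at least $c$. Outside a set of measure $O(h)$, these directions are free, so they satisfy $u_j\ge\kappa'/2$. Whatever the sign of $\kappa'$, we conclude that $\kappa\le C(\|u_j\|_{L^1}+d+\varepsilon)$. Proposition~\ref{prop:L1} completes the proof.
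\end{proof}

\begin{proposition}[Height bound]\label{prop:height}
We have $h\le C\varepsilon\log(1/\varepsilon)$.
\end{proposition}

\begin{proof}
Since $h\ge\varepsilon$, it suffices to exclude a subsequence with $\varepsilon\log(1/h)=o(h)$. Along such a subsequence, Lemma~\ref{lem:barrier} shows that $\Omega$ contains no cone \eqref{eq:cone} with a fixed $b>0$. We will find such a cone.

By Proposition~\ref{prop:L1} and Lemma~\ref{lem:inner}, we have $d=o(h)$ and $|x_i-x_j|\ge2-o(h)$. The distance to the nearest center has no local maximum in $\Omega$, because each point of $\Omega$ has at most two nearest centers. Its maximum over $\overline\Omega$ is therefore attained on $\Gamma$. The centers cannot be $o(h)$-admissible, since $h_*=h/C_1$ and $\varepsilon=o(h)$. Hence there are a fixed $b\in(0,1)$ and a point $x\in\Gamma$ with
\[
|x-x_i|\ge1+2bh\qquad\text{for all }i .
\]
Let $x\in V_j$. We take the limit of $(\Gamma-x)/h$ and distinguish two cases.

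\emph{No other sphere is within $O(h)$ of $x$.} Here $(|x-x_i|-1)/h\to\infty$ for all $i\ne j$. By \eqref{eq:admissible}, the limit lies in a slab orthogonal to $\lim\pi_j(x)$. By Lemma~\ref{lem:flat}, it consists of $Q'\in\{1,2\}$ planes, counted with multiplicity. For each fixed $L$, the directions within $Lh$ of $\pi_j(x)$ are free. By varifold convergence and \eqref{eq:area}, the integral of $m_j$ over these directions is $(Q'\pi L^2+o(1))h^2$. Then \eqref{eq:free} gives $(Q'-1)\pi L^2\le C$ for every $L$. Thus $Q'=1$, and the only plane is the one through the origin.

\emph{Another sphere is within $O(h)$ of $x$.} Here $|x-x_i|\le1+Ch$ for some $i\ne j$, so $\pi_i(x)+\pi_j(x)\to0$. The limit again lies in a slab, and it consists of at most two parallel planes. One of them passes through the origin. It is the first plane as seen from $x_j$ or as seen from $x_i$. After exchanging $i$ and $j$ if necessary, it is the first as seen from $x_j$.

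In both cases, Hausdorff convergence and $B_{1-h}(x_j)\subset\Omega$ show that $\Gamma$ misses the cone \eqref{eq:cone} with $e=\pi_j(x)$. The cone is connected and contains $x_j$, so it lies in $\Omega$. This is the required contradiction.
\end{proof}

\subsection{The quantitative theorem}

Let $\mathcal F_N$ be the family of unions of $N$ pairwise disjoint open balls of radius $N^{-1/3}$. The closures of the balls may touch. Each member of $\mathcal F_N$ has volume $|B|$ and perimeter $P_N:=4\pi N^{1/3}$.

\begin{theorem}[Sharp Alexandrov theorem with bubbling]\label{thm:alexandrov}
For each $\Lambda>0$ there are $\varepsilon_0\in(0,\frac12)$ and $C>0$ with the following property. Let $\Omega\subset\R^3$ be a bounded open set with $C^2$ boundary, $|\Omega|=|B|$, and $P(\Omega)\le\Lambda$. Suppose that $\varepsilon:=\|\HH-\lambda\|_{L^2(\partial\Omega)}\le\varepsilon_0$ for some $\lambda\in\R$. Then there are $N\le C$ and $F\in\mathcal F_N$ such that
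\begin{subequations}\label{eq:main}
\begin{align}
|\Omega\triangle F|&\le C\varepsilon,\label{eq:main-volume}\\
\sup_{\Omega\triangle F}\dist(\cdot,\partial F)&\le C\varepsilon\log(1/\varepsilon),\label{eq:main-distance}\\
|P(\Omega)-P_N|&\le C\varepsilon^2\log^2(1/\varepsilon).\label{eq:main-area}
\end{align}
\end{subequations}
The right-hand sides are read as zero if $\varepsilon=0$.
\end{theorem}

\begin{proof}
Otherwise there are sets $\Omega_k$, with $\varepsilon_k\to0$, for which the conclusion fails with $C=k$. By Theorem~\ref{thm:JN}, $\varepsilon_k>0$ and $\lambda_k$ is bounded above and away from zero. Since $\varepsilon$ is invariant under dilations, we may rescale by bounded factors so that $\lambda=2$. We are then in the setting of Section~\ref{sec:centers}.

Proposition~\ref{prop:height} gives $h\le C\varepsilon\log(1/\varepsilon)$, so $h^{5/4}\le\varepsilon$. Proposition~\ref{prop:L1} and Lemma~\ref{lem:inner} then give
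\[
\|u_j\|_{L^1}\le C\varepsilon,\qquad B_{1-C\varepsilon}(x_j)\subset\Omega\cap V_j,\qquad |x_i-x_j|\ge2-C\varepsilon .
\]
In particular, $|(\Omega\cap V_j)\triangle B_1(x_j)|\le C\varepsilon$. Define $R$ by $|\Omega|=4\pi NR^3/3$. By Proposition~\ref{prop:quant}, $R=1+O(\varepsilon)$ and
\begin{equation}\label{eq:gap}
P(\Omega)-4\pi NR^2=\Bigl(P(\Omega)-2|\Omega|-\frac{4\pi N}3\Bigr)+\frac{4\pi N}3(2R+1)(R-1)^2=O(h^2).
\end{equation}
Consider each maximal group of centers linked by contact pairs, and dilate it by a factor $1+C\varepsilon$ about one of its members. The centers move by $O(\varepsilon)$, and for $C$ large their mutual distances become at least $2R$. Let $F$ be the union of the balls of radius $R$ about the new centers. Then $|\Omega\triangle F|\le C\varepsilon$, and $\Omega\triangle F$ lies within $Ch$ of $\partial F$ by \eqref{eq:admissible}. After scaling back, \eqref{eq:main} holds along a subsequence with a fixed constant, which is a contradiction.
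\end{proof}

\section{Convergence of structure-preserving flows}\label{sec:flows}

We normalize the enclosed volume to be $|B|$.

\subsection{Discrete flows and flat flows}

The following definition is a time-discrete form of \eqref{eq:structure}. It also allows schemes that enforce the volume by a penalty.

\begin{definition}[Structure-preserving discrete flow]\label{def:discrete}
Let $0<\tau\le1$ and $K\ge1$. Consider bounded sets $\Omega^m$, $m\ge0$, that are open with $C^2$ boundary for $m\ge1$. They form a \emph{structure-preserving discrete flow} if there are energies $\EE^m\ge P(\Omega^m)$ and multipliers $\lambda^m$ such that, for $m\ge1$,
\begin{equation}\label{eq:discrete}
\tau\|\HH-\lambda^m\|_{L^2(\partial\Omega^m)}^2+\tau^{-1}|\Omega^m\triangle\Omega^{m-1}|^2\le K(\EE^{m-1}-\EE^m),
\end{equation}
and such that $|\Omega^m|=|B|$ and $\EE^m=P(\Omega^m)$ whenever $\|\HH-\lambda^m\|_{L^2(\partial\Omega^m)}\le1/K$. We set $\Omega(t)=\Omega^{\lfloor t/\tau\rfloor}$.
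\end{definition}

The main example is the scheme of \cite{MSS}. Let $\Omega^0$ be a bounded set of finite perimeter with $|\Omega^0|=|B|$ and $P(\Omega^0)\le\Lambda$. Let $\mathsf d^{m-1}$ be the signed distance to $\partial\Omega^{m-1}$, negative inside. The set $\Omega^m$ minimizes
\[
P(\Omega)+\tau^{-1/2}\bigl||\Omega|-|B|\bigr|+\tau^{-1}\int_\Omega\mathsf d^{m-1}\dd x .
\]
Let $\EE^m$ be the sum of the first two terms at $\Omega^m$, and let $\mathcal D^m=\int_{\Omega^m\triangle\Omega^{m-1}}|\mathsf d^{m-1}|\dd x$. We use the following facts from \cite{MSS}. In $\R^3$, the minimizers are bounded sets with $C^2$ boundary. They satisfy $\HH=\lambda^m-\mathsf d^{m-1}/\tau$, with $|\lambda^m|=\tau^{-1/2}$ whenever $|\Omega^m|\ne|B|$. Moreover, for $0<\rho\le c\sqrt\tau$,
\begin{gather*}
\mathcal D^m\le\tau(\EE^{m-1}-\EE^m),\qquad
\int_{\partial\Omega^m}(\mathsf d^{m-1})^2\dd\mu\le C\mathcal D^m,\\
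|\Omega^m\triangle\Omega^{m-1}|\le C\bigl(\rho\Lambda+\mathcal D^m/\rho\bigr).
\end{gather*}
Along a subsequence $\tau\to0$, the sets $\Omega(t)$ converge in $L^1$ for every $t$. Any such limit is a \emph{flat flow}.

Choosing $\rho=c(\mathcal D^m/\Lambda)^{1/2}$ gives \eqref{eq:discrete}. If $\|\HH-\lambda^m\|_{L^2}$ is small, Theorem~\ref{thm:JN} bounds $\lambda^m$. For small $\tau$, this forces $|\Omega^m|=|B|$. Thus, for small $\tau$, the scheme is a structure-preserving discrete flow with $K$ depending only on $\Lambda$.

\subsection{Convergence to equilibrium}

\begin{theorem}[Convergence to a union of balls]\label{thm:convergence}
Let $\Omega(t)\subset\R^3$, $t\ge0$, be one of the following:
\begin{itemize}
\item[(a)] a global smooth embedded solution of \eqref{eq:flow} with $|\Omega(0)|=|B|$ and $P(\Omega(0))\le\Lambda$;
\item[(b)] a structure-preserving discrete flow with $\EE^0\le\Lambda$;
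\item[(c)] a flat flow from a bounded set with volume $|B|$ and perimeter at most $\Lambda$.
\end{itemize}
Then there are $N\ge1$, $F\in\mathcal F_N$, and $t_0\ge0$ such that $P(\Omega(t))\to P(F)$ and
\begin{equation}\label{eq:rate}
|\Omega(t)\triangle F|\le C\exp\bigl(-c(t-t_0)^{1/3}\bigr),\qquad t\ge t_0 .
\end{equation}
Moreover,
\begin{equation}\label{eq:length}
\sum_{n\ge1}|\Omega(n)\triangle\Omega(n-1)|\le C .
\end{equation}
The constants $C,c>0$ depend only on $\Lambda$ and, in case (b), on $K$. They do not depend on $\tau$. The time $t_0$ may depend on the flow.
\end{theorem}

\begin{proof}
\emph{Estimates on unit time intervals.} Set $\EE_n=P(\Omega(n))$ in case (a) and $\EE_n=\EE^{\lfloor n/\tau\rfloor}$ in case (b). In case (c), let $\EE_n$ be the limit of the discrete values along a diagonal subsequence. Put $D_n=\EE_{n-1}-\EE_n\ge0$. We claim that, for each $n\ge1$, there is $N_n\le C$ with
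\begin{subequations}\label{eq:unit}
\begin{gather}
|\EE_n-P_{N_n}|\le CD_n\log^2(2+1/D_n),\label{eq:unit-energy}\\
\inf_{F\in\mathcal F_{N_n}}|\Omega(n)\triangle F|+\sup_{n-1\le t\le n}|\Omega(t)\triangle\Omega(n)|\le C\sqrt{D_n}.\label{eq:unit-distance}
\end{gather}
\end{subequations}
The right-hand side of \eqref{eq:unit-energy} is read as zero if $D_n=0$.

In cases (a) and (b), the bound on the supremum follows from \eqref{eq:structure} or \eqref{eq:discrete} by the Cauchy--Schwarz inequality. The other bounds are trivial unless $D_n$ is small. By averaging, there is $t\in[n-1,n]$ at which $\|\HH-\lambda\|_{L^2}^2\le CD_n$ for some $\lambda$. If $D_n$ is small, then $|\Omega(t)|=|B|$ and $\EE_n\le P(\Omega(t))\le\EE_{n-1}$. Theorem~\ref{thm:alexandrov} applied to $\Omega(t)$ gives \eqref{eq:unit}. Since $N_n$ takes finitely many values, these inequalities pass to the limit $\tau\to0$. This proves the claim in case (c).

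\emph{Decay.} The energies decrease and $D_n\to0$. By \eqref{eq:unit-energy}, $\EE_n$ converges to some $P_N$. Set $a_n=\EE_n-P_N\ge0$, and choose $n_0$ such that $a_{n_0}$ is below a small constant depending only on $\Lambda$ and $K$. For $n>n_0$, \eqref{eq:unit-energy} forces $N_n=N$. It also gives $a_n\le C\sqrt{D_n}$, and hence $\log(2+1/D_n)\le C\log(1/a_n)$ as long as $a_n>0$. With $L_n=\log(1/a_n)$, we obtain
\[
a_{n-1}\ge a_n(1+cL_n^{-2}),\qquad\text{so that}\qquad L_n^3-L_{n-1}^3\ge L_n^2(L_n-L_{n-1})\ge c .
\]
Therefore $D_{n+1}\le a_n\le\exp(-c(n-n_0)^{1/3})$ for all $n\ge n_0$.

Summing \eqref{eq:unit-distance} shows that $\Omega(t)$ converges in $L^1$ to a set $F$, with the rate \eqref{eq:rate} and $t_0=n_0$. The family $\mathcal F_N$ is closed in $L^1$, so \eqref{eq:unit-distance} also gives $F\in\mathcal F_N$. Finally, $P(\Omega(t))\le\EE_{\lfloor t\rfloor}\to P(F)$. Lower semicontinuity then gives convergence of the perimeter.

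\emph{Total length.} It suffices to bound $\sum_n\sqrt{D_n}$. Let $\gamma(s)=\min_M|s-P_M|$. By \eqref{eq:unit-energy}, $\gamma(\EE_n)\le CD_n^{3/4}$. If $D_n<\gamma(\EE_n)/2$, then
\[
\sqrt{D_n}\le CD_n\,\gamma(\EE_n)^{-2/3}\le C\int_{\EE_n}^{\EE_{n-1}}\gamma(s)^{-2/3}\dd s,
\]
and these terms have a bounded sum. Among the other indices, consider those with $2^{-k}\le D_n<2^{1-k}$. The corresponding intervals $(\EE_n,\EE_{n-1})$ are disjoint and lie within $C2^{-k}$ of one of boundedly many values $P_M$. There are thus at most $C$ such indices for each $k$. Summation over $k$ proves \eqref{eq:length}.
\end{proof}

\section{Examples}\label{sec:examples}

We test the three estimates of Theorem~\ref{thm:alexandrov} on explicit surfaces.

\paragraph{Example 1: Ellipsoids.}
For an ellipsoid with semiaxes $1+\delta$, $1$, and $(1+\delta)^{-1}$, we have $\|\HH-2\|_{L^2}\le C\delta$, while the $L^1$ distance to every ball is at least $c\delta$. Hence \eqref{eq:main-volume} is optimal.

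\paragraph{Example 2: Two spheres joined by a neck.}
Let $\chi:[0,1]\to[0,1]$ be smooth, with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,1]$. For small $\delta>0$, set
\[
\sigma(r)=r+\frac{\delta\chi(r)}r,\qquad z(r)=\int_{r_\delta}^r\frac{\sigma(s)}{\sqrt{1-\sigma(s)^2}}\dd s,\qquad r_\delta\le r\le1,
\]
where $r_\delta=\delta+O(\delta^2)$ is the smaller root of $r^2+\delta=r$. Rotate this graph about the $z$-axis, close it with an upper unit hemisphere, and reflect in $\{z=0\}$. Near $r=r_\delta$, the result is a Delaunay neck, so it is a smooth embedded sphere. Let $\Omega$ be the enclosed set. On the graph,
\[
\HH=(r\sigma)'/r=2+\delta\chi'/r .
\]
Thus $\varepsilon=\|\HH-2\|_{L^2}$ is comparable to $\delta$.

The center of the upper hemisphere is at height $z(1)\ge1+\delta\log(1/\delta)-C\delta$. Suppose that $\partial\Omega$ lies within a small distance $s$ of two equal spheres bounding disjoint balls. Then their centers and radii are within $Cs$ of those of the two hemispheres. The waist $\{r=r_\delta,\ z=0\}$ is at distance at least $z(1)-1-Cs$ from both spheres, so $s\ge c\delta\log(1/\delta)$. Hence \eqref{eq:main-distance} is optimal.

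Writing the volume as $\int\pi r^2\dd z$, we find that the graph contributes
\[
2\pi\int_{r_\delta}^1r\,G(r,\sigma(r))\dd r,\qquad G(r,\sigma)=\frac{1-r\sigma}{\sqrt{1-\sigma^2}},
\]
to $P(\Omega)-2|\Omega|$. Since $\partial_\sigma G=(\sigma-r)(1-\sigma^2)^{-3/2}$, we have $G(r,\sigma)\ge G(r,r)+\frac12(\sigma-r)^2$. Comparison with the round sphere, for which $\sigma=r$, gives
\[
P(\Omega)-2|\Omega|-\frac{8\pi}3\ge2\pi\delta^2\log(1/\delta)-C\delta^2 .
\]
By the identity in \eqref{eq:gap}, the area exceeds that of two equal balls of the same total volume by at least $c\varepsilon^2\log(1/\varepsilon)$. Hence at most one logarithm can be removed from \eqref{eq:main-area}.

\section{Conclusions}\label{sec:conclusions}

In three dimensions, volume conservation and area dissipation force VP-MCF to converge to a fixed union of equal balls, whether or not these balls touch. This holds for flat flows, global smooth embedded flows, and the time discretizations of Definition~\ref{def:discrete}. It follows from an Alexandrov theorem whose two distance estimates are optimal.

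Several questions remain. We have not closed the gap of one logarithm between \eqref{eq:main-area} and Example~2. Removing that logarithm would improve the exponent in \eqref{eq:rate} from $1/3$ to $1/2$. We have also not constructed a flow whose limit consists of tangent balls. Fully discrete finite element schemes, including those of \cite{BLW}, are not covered, because their discrete curvature is not the mean curvature of a $C^2$ surface. Nor is surface diffusion, which can pinch off in finite time \cite{Wh}. Its dissipation controls $\nabla\HH$, and the Poincar\'e inequality needed to pass to $\HH-\overline\HH$ degenerates across thin necks.

\end{document}
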